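\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,cite}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Main result}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\numberwithin{equation}{section}
\usepackage[colorlinks=true]{hyperref}

\begin{document}

\title[Uniqueness of Whitham waves]{Uniqueness of the full family of Whitham solitary and periodic waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the supercritical solitary waves of the gravity Whitham equation. Up to translation there is exactly one of each height between zero and that of the highest wave, and they form a single curve, analytic except at its ends. Bell-shaped waves of any given period likewise form a single curve, parameterised by the distance from the crest to the critical level. In particular, every period has exactly one highest wave. As the period grows, the periodic curves converge uniformly to the solitary one. The speed, in contrast, does not determine the wave: infinitely many smooth waves travel exactly as fast as the highest. The proofs rest on quadratic identities for the difference of two solutions and are not computer assisted.
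\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
\noindent This paper concerns uniqueness of travelling waves for the Whitham equation
\[
u_t+(Lu+u^2)_x=0,
\]
a model for gravity waves on water of finite depth, in which $L=K\ast{}$ is the Fourier multiplier with symbol $m(\xi)=\sqrt{\tanh(\xi)/\xi}$. A wave $u=\varphi(x-\mu t)$ of speed $\mu$ is described by a bounded and continuous solution of
\begin{equation}\label{eq:steady}
-\mu\varphi+L\varphi+\varphi^2=0 .
\end{equation}
A nonzero solution is \emph{solitary} if it tends to zero at $\pm\infty$. By a \emph{bell-shaped wave of period} $P\in(0,\infty]$ we mean a nonconstant even solution, nonincreasing on $(0,P/2)$, which is solitary if $P=\infty$, and $P$-periodic with $\mu\le1$ if $P<\infty$. The last inequality is only a normalisation, since \eqref{eq:steady} is invariant under the Galilean transformation $(\varphi,\mu)\mapsto(\varphi+1-\mu,2-\mu)$.

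Existence is well understood. Ehrnstr\"om and Wahl\'en \cite{EW19} found for each finite period a curve of bell-shaped waves leading to a highest one, with $\varphi(0)=\frac\mu2$; the exact form of its cusp is given in \cite{EMV}. Small solitary waves were constructed in \cite{EGW,SW}, and a global curve reaching a highest solitary wave by Truong, Wahl\'en and Wheeler \cite{TWW}. Our starting point is the work of Ehrnstr\"om, Nik and Walker \cite{ENW}. They fix a \emph{relative height} $\lambda\in(0,1]$, take periodic waves with $\varphi(0)=\lambda\frac\mu2$, and show that a subsequence converges locally uniformly as $P\to\infty$. The Galilean transform of the limit is an exponentially decaying solitary wave, smooth if $\lambda<1$, with $1<\mu<2$ and
\begin{equation}\label{eq:lambda}
\mu-2\varphi(0)=(1-\lambda)(2-\mu).
\end{equation}
We take \eqref{eq:lambda} as the definition of $\lambda$ for any bell-shaped solitary wave. A further family was obtained variationally in \cite{AES}.

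These results leave open whether the different families agree, whether the one in \cite{ENW} is continuous or independent of the subsequences, and whether two solitary waves can share their height or their speed. The last question is raised in \cite[Section 4]{ENW}. The uniqueness results that we know of beyond small amplitude are computer assisted and concern particular waves. Cadiot \cite{Cadiot} validates a piece of a solitary branch by a fixed-point argument. Enciso, G\'omez-Serrano and Vergara \cite{EGV} construct a convex and locally unique highest wave of period $2\pi$, and have announced in lectures that it is the only monotone highest wave of that period.

We answer these questions for waves of all sizes. The useful parameter is the Galilean invariant
\[
\eps=\mu-2\varphi(0),
\]
which plays the role of the fluid speed at the crest in Nekrasov's formulation of Stokes waves. Put $m_P=m(2\pi/P)$ and $m_\infty=1$. The following statement collects Proposition~\ref{prop:symmetry}, Theorems~\ref{thm:curve} and~\ref{thm:height}, Corollary~\ref{cor:limit} and Propositions~\ref{prop:speed} and~\ref{prop:samespeed}.

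\begin{theorem*}
Let $P\in(0,\infty]$.
\begin{itemize}
\item[(i)] There is exactly one bell-shaped wave of period $P$ for each $\eps\in[0,m_P)$, and none for other $\eps$. It depends continuously on $\eps$ in the supremum norm, and real-analytically for $\eps>0$. In particular, the highest wave of period $P$ is unique.
\item[(ii)] Every solitary wave with $\mu\ge1$ is a translate of a bell-shaped one, and has $1<\mu<\frac43$. If $\mu_*$ is the speed of the highest solitary wave, each of the maps $\varphi\mapsto\varphi(0)\in(0,\frac{\mu_*}2]$ and $\varphi\mapsto\lambda\in(0,1]$ is a bijection on the bell-shaped solitary waves. The inverses are continuous, and real-analytic on the open intervals.
\item[(iii)] As $P\to\infty$, the Galilean transforms of the bell-shaped periodic waves of relative height $\lambda$ converge to the solitary wave with parameter $\lambda$. No subsequence is needed, and the convergence is uniform in $|x|\le P/2$ and $\lambda\in(0,1]$.
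\item[(iv)] Infinitely many bell-shaped waves of period $P$ have the same speed as the highest one.
\end{itemize}
\end{theorem*}

\noindent Thus the waves of \cite{EGW,SW,TWW,ENW,AES} all lie on one curve. We do not treat solitary waves with $\mu<1$, which could not be waves of elevation. For finite $P$ and $\lambda<1$, we prove that $\lambda$ (rather than $\eps$) determines the wave only when $P$ is large, depending on $\lambda$.

Several ideas come from elsewhere. For $P=\infty$, uniqueness follows from a Hamiltonian identity of the kind found by Cabr\'e and Sire \cite{CS}. Frank, Lenzmann and Silvestre \cite{FLS} used such an identity to show that a decaying radial solution of a fractional Schr\"odinger equation with monotone potential is trivial if it vanishes at the origin. Here the two waves under comparison may have different speeds, and the additional term has a good sign because these are supercritical. For $P<\infty$ the trough contributes a term of unknown sign. We remove it with a singular multiplier, reminiscent of the weights in \cite{CCF,LLR}, and conclude by a transport argument. Part (iv) uses Plotnikov's observation \cite{Plotnikov}, made for the Euler equations, that the Morse index is unbounded near a highest wave. Sections~\ref{sec:prelim} and~\ref{sec:properties} contain the properties of the kernel and of solutions, and the classification is carried out in Section~\ref{sec:classification}.

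\section{Preliminaries}\label{sec:prelim}
\noindent We first recall the facts about $K$ that will be used. Let $K_P=\sum_{n\in\Z}K(\cdot+nP)$, $K_\infty=K$ and $I_P=(0,P/2)$.

\begin{lemma}{\rm\cite[Sections 2 and 3]{EW19}}\label{lem:kernel}
The kernel $K$ has unit integral, and
\[
K(x)=\frac1\pi\sum_{n\ge1}\int_{(n-\frac12)\pi}^{n\pi}e^{-s|x|}\sqrt{\frac{|\tan s|}{s}}\,\rd s,\qquad x\neq0 .
\]
The difference $K(x)-(2\pi|x|)^{-1/2}$ is smooth on $\R$, and $K_P$ is even, positive and strictly decreasing on $I_P$.
\end{lemma}

\noindent Consequently there is a non-atomic probability measure on $s\in[\frac\pi2,\infty)$, whose mean and variance we denote by $\E$ and $\Var$, such that
\begin{equation}\label{eq:mixture}
L=\E L_s,\qquad L_sf=\tfrac s2e^{-s|\cdot|}\ast f,\qquad m(\xi)=\E\frac{s^2}{s^2+\xi^2}.
\end{equation}
On odd functions, $P$-periodic if $P<\infty$, the operator $L$ acts as an integral operator on $I_P$ with the symmetric kernel
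\[
k_P(x,y)=K_P(x-y)-K_P(x+y)>0 .
\]
We write $X_P$ for the space of even continuous functions which are $P$-periodic, or have a finite limit at infinity if $P=\infty$, with the supremum norm. We also put $\|f\|_*=\sup_y\int_y^{y+1}|f|\,\rd x$.

\begin{lemma}\label{lem:second}
There is a constant $C$ such that, if $\alpha\in[0,\frac12]$ and $|f(x)|\le M|x|^\alpha$ on $\R$, then
\[
|Lf(x)+Lf(-x)-2Lf(0)|\le CM|x|^{\alpha+1/2}.
\]
\end{lemma}

\begin{proof}
The left-hand side is at most $M\int|K(y+x)+K(y-x)-2K(y)||y|^\alpha\,\rd y$. Use $K(z)\lesssim|z|^{-1/2}$ where $|y|\le2|x|$, and $K''(z)\lesssim|z|^{-5/2}$ elsewhere.
\end{proof}

\noindent Next is the Hamiltonian identity mentioned in the introduction.

\begin{lemma}\label{lem:hamilton}
If $v\in X_\infty$ is locally absolutely continuous with $\|v'\|_*<\infty$, then
\[
\lim_{R\to\infty}2\int_0^Rv\,(Lv)'\,\rd x=v(\infty)^2-\E\big[(L_sv(0))^2\big].
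\]
\end{lemma}

\begin{proof}
The function $f=L_sv$ satisfies $v=f-s^{-2}f''$ and $f'(0)=0$, so that
\[
2\int_0^Rvf'\,\rd x=f(R)^2-s^{-2}f'(R)^2-f(0)^2 .
\]
As $\|f'\|_*\le\|v'\|_*$, we may apply $\E$ and use Fubini's theorem. Both $|f|$ and $|f'|/s$ are bounded by $\|v\|_\infty$, while $f(R)\to v(\infty)$ and $f'(R)\to0$. Dominated convergence gives the claim.
\end{proof}

\noindent The last lemma is needed only to pass from the parameter $\eps$ to the height and to $\lambda$.

\begin{lemma}\label{lem:numbers}
One has
\[
\text{\rm(i)}\quad \E e^{-sx}\ge\tfrac23e^{-5x/2}\ \text{ for }x\ge0,
\qquad\qquad
\text{\rm(ii)}\quad \E\Big[\Big(\frac5{5+4s}\Big)^2\Big]\le\frac1{10}.
\]
\end{lemma}

\begin{proof}
(i) Let $T(x)=\E e^{-sx}$. Then $T(0)=1$ and $-T'(x)=2K(x)=\sqrt{2/(\pi x)}-Q(x)$, where
\[
Q(x)=\frac2\pi\int_0^\infty\frac{1-\sqrt{\tanh\xi}}{\sqrt\xi}\cos(x\xi)\,\rd\xi .
\]
With $q=e^{-2\xi}$ and $\gamma_j=4^{-j}\binom{2j}j\le(\pi j)^{-1/2}$ we have
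\[
0\le1-\sqrt{\tanh\xi}=q-\sum_{j\ge1}\gamma_j(q^{2j}-q^{2j+1})\le q .
\]
Hence $0\le Q(0)-Q(x)\le\frac{x^2}\pi\int_0^\infty\xi^{3/2}e^{-2\xi}\,\rd\xi\le\frac{x^2}{13}$, and
\[
c:=Q(0)=\sqrt{\tfrac2\pi}\Big(1-\sum_{j\ge1}\gamma_j\big((2j)^{-1/2}-(2j+1)^{-1/2}\big)\Big).
\]
The first two terms of the sum are $0.0648\ldots$ and $0.0197\ldots$, and the $j$th lies between $0$ and $1/(10j^2)$. The sum is therefore in $(0.084,0.13)$, and $0.69<c<0.74$. At $x=\frac14$ we obtain
\[
T\ge0.2017+\tfrac c4,\qquad 1.595-c\le-T'\le1.601-c,
\]
so that $\frac52T+T'>0$ and $\frac38T-\frac14T'>0.358$ at this point. The function $J(x)=e^{5x/2}T(x)$ is an average of exponentials, hence convex, and $J'(\frac14)>0$. Thus, for $x\ge0$,
\[
J(x)\ge J(\tfrac14)-\tfrac14J'(\tfrac14)>0.358\,e^{5/8}>\tfrac23 .
\]

(ii) Let $w=25/(16s^2)\in(0,\frac{16}{25})$. From \eqref{eq:mixture} and $m(\xi)=1-\frac16\xi^2+\frac{19}{360}\xi^4+O(\xi^6)$ we get $\E w=\frac{25}{96}$ and $\E w^2=\frac{625}{256}\cdot\frac{19}{360}$. We must bound $\E f(w)$, where $f(w)=w/(1+\sqrt w)^2$. As $f'(w)=(1+\sqrt w)^{-3}$ is convex, the divided difference
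\[
\frac{f(w)-f(\frac19)-f'(\frac19)(w-\frac19)}{(w-\frac19)^2}
\]
increases with $w$. Its value at $w=\frac{16}{25}$ is $-0.314\ldots$, and therefore
\[
\E f(w)\le\tfrac1{16}+\tfrac{27}{64}\E\big[w-\tfrac19\big]-0.31\,\E\big[(w-\tfrac19)^2\big]=0.0996\ldots\qedhere
\]
\end{proof}

\section{Properties of solutions}\label{sec:properties}
\noindent In the Galilean invariant unknown $h=\mu-2\varphi$, equation \eqref{eq:steady} reads
\begin{equation}\label{eq:h}
\tfrac12h^2-Lh=A,
\end{equation}
with $A=\frac12\mu^2-\mu$. We call a nonconstant $h\in X_P$ a \emph{$P$-profile} if it is nondecreasing on $I_P$ and solves \eqref{eq:h} for some constant $A$.

\begin{proposition}\label{prop:profile}
Let $h$ be a $P$-profile and $\eps=h(0)$.
\begin{itemize}
\item[(i)] $h$ is nonnegative and locally absolutely continuous, and $h'>0$ a.e.\ in $I_P$.
\item[(ii)] For $g\in L^2(I_P)$, extended to be odd, and $P$-periodic if $P<\infty$,
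\begin{equation}\label{eq:odd}
\int_{I_P}g\,Lg\,\rd x\le\int_{I_P}hg^2\,\rd x .
\end{equation}
\item[(iii)] One has $\eps<m_P$ and $1+2A>0$. The number $\nu=1-\sqrt{1+2A}$ satisfies $\eps<\nu<1$ and $h\le2-\nu$. If $P=\infty$, then $h(\infty)=2-\nu>1$.
\end{itemize}
\end{proposition}

\noindent By (iii), $P$-profiles are in one-to-one correspondence with bell-shaped waves of period $P$. The speed is $\mu=\nu$ for $P<\infty$, and $\mu=2-\nu$ for $P=\infty$.

\begin{proof}
(i) The function $Lh$ is locally absolutely continuous, with derivative $\int_{I_P}k_P(x,y)\,\rd h(y)>0$ a.e.\ in $I_P$. By \eqref{eq:h}, $h^2$ is locally absolutely continuous with positive derivative a.e.\ in $I_P$. As $h$ is continuous and nondecreasing there, (i) follows, and
\begin{equation}\label{eq:derivative}
h(x)h'(x)=Lh'(x)=\int_{I_P}k_P(x,y)h'(y)\,\rd y .
\end{equation}

(ii) This is Schur's test: multiply
\[
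2g(x)g(y)\le g(x)^2\frac{h'(y)}{h'(x)}+g(y)^2\frac{h'(x)}{h'(y)}
\]
by $k_P(x,y)$, integrate, and use \eqref{eq:derivative}.

(iii) Write \eqref{eq:h} as $(h-1)^2=1+2A+2(Lh-h)$. At $x=0$ this gives $(1-\eps)^2>1+2A$. If $P<\infty$, averaging over a period gives $1+2A>0$, and evaluation at $P/2$ gives $h\le2-\nu$. Moreover, $\int_{I_P}(h-m_P)h'\sin(2\pi x/P)\,\rd x=0$ by \eqref{eq:derivative}. Hence $\eps<m_P<1$, and then $\eps<\nu$.

If $P=\infty$, let $\mu=h(\infty)$. Then $1+2A=(\mu-1)^2$, and $\varphi=\frac12(\mu-h)$ is a positive solitary wave. Any solitary wave satisfies, by dominated convergence,
\begin{equation}\label{eq:mass}
\int_{-R}^R\varphi(\mu-1-\varphi)\,\rd x=\int_\R K(y)\int_{-R}^R\big(\varphi(x-y)-\varphi(x)\big)\,\rd x\,\rd y\to0
\end{equation}
as $R\to\infty$ (cf.\ \cite{TWW,ENW}). Thus $\mu>1$. Finally, $|1-\eps|>\mu-1$ and $\eps<\mu$ give $\eps<2-\mu=\nu$.
\end{proof}

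\noindent The next lemma is the upper cusp estimate of \cite{EW19}, which we need without assumptions of sign or symmetry.

\begin{lemma}\label{lem:cusp}
If $h$ is a bounded solution of \eqref{eq:h} with $h(0)=0$, then $|h(x)|\lesssim|x|^{1/2}$.
\end{lemma}

\begin{proof}
We have $h(x)^2+h(-x)^2=2(Lh(x)+Lh(-x)-2Lh(0))$. By Lemma~\ref{lem:second}, a bound $|h|\le M|x|^\alpha$ with $\alpha\in[0,\frac12]$ implies $|h|\le\sqrt{2CM}\,|x|^{\alpha/2+1/4}$. Iterating from $\alpha=0$ gives $|h|\le2C|x|^{1/2}$.
\end{proof}

\noindent Symmetry of solitary waves was established by moving planes in \cite{BEP}. We give a version of the argument that allows cusps and does not presuppose $\varphi\le\frac\mu2$.

\begin{proposition}\label{prop:symmetry}
Every solitary wave with $\mu\ge1$ is a translate of a bell-shaped one.
\end{proposition}

\begin{proof}
By \eqref{eq:mass}, $\mu\ne1$. So $h=\mu-2\varphi$ tends to $\mu>1$ at $\pm\infty$. Let $t_0$ be its largest zero, or $-\infty$ if there is none. The functions $u_t(x)=h(t+x)-h(t-x)$ and $b_t(x)=\frac12(h(t+x)+h(t-x))$ satisfy
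\begin{equation}\label{eq:planes}
b_t(x)u_t(x)=\int_0^\infty k_\infty(x,y)u_t(y)\,\rd y,\qquad x>0 .
\end{equation}
If $u_t$ is negative somewhere in $(0,\infty)$, it has a negative minimum at some $x>0$, where \eqref{eq:planes} yields
\begin{equation}\label{eq:minimum}
h(t+x)<b_t(x)\le\int_{\{y>0\,:\,u_t(y)<0\}}K(x-y)\,\rd y\le1 .
\end{equation}
This is impossible for large $t$. Let $t_*$ be the infimum of those $t>t_0$ for which $u_r\ge0$ on $(0,\infty)$ for all $r\ge t$. Then $h$ is nondecreasing on $(t_*,\infty)$, so $t_*$ is finite, and $u=u_{t_*}\ge0$ on $(0,\infty)$. It remains to show that $u\equiv0$. If not, \eqref{eq:planes} gives $u>0$ on $(0,\infty)$.

\smallskip
\noindent\textbf{Case 1.} If $t_*>t_0$, there are $t_j\nearrow t_*$ and $x_j>0$ for which \eqref{eq:minimum} holds. The $x_j$ are bounded, and the indicator functions of $\{y>0:u_{t_j}(y)<0\}$ tend to zero pointwise. Hence the integrals in \eqref{eq:minimum} tend to zero. But $h(t_j+x_j)$ has a positive lower bound for large $j$, a contradiction.

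\smallskip
\noindent\textbf{Case 2.} If $t_*=t_0$, then $|b_{t_*}(x)|+u(x)\lesssim x^{1/2}$ by Lemma~\ref{lem:cusp}. For $0<x<y<1$, convexity gives $k_\infty(x,y)\ge2x|K'(2y)|\gtrsim xy^{-3/2}$. By \eqref{eq:planes}, the bounded positive function $U(x)=x^{-1/2}u(x)$ therefore satisfies $U(x)\gtrsim\int_x^1U(y)y^{-1}\,\rd y$. This shows first that $U\gtrsim1$ near $0$, and then that $U(x)\gtrsim\log(1/x)$ there, again a contradiction.
\end{proof}

\noindent If $h_1,h_2$ are $P$-profiles and $b=\frac12(h_1+h_2)$, then $v=h_1-h_2$ solves
\begin{equation}\label{eq:linear}
bv-Lv=\text{constant}.
\end{equation}
For $h_1=h_2$, equation \eqref{eq:linear} is the linearisation of \eqref{eq:h}. We shall show that its solutions are determined by their value at the crest. In the periodic case this requires a variant of \eqref{eq:odd} for half-integer frequencies. There we rescale $x$, and accordingly $s$ in \eqref{eq:mixture}, so that the period is $2\pi$, and put
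\[
\Omega_n=n\,m\Big(\frac{2\pi n}P\Big)=\E\frac{ns^2}{s^2+n^2},\qquad \kappa_n=\Omega_{n+1}-\Omega_n,\qquad n\ge0 .
\]
Since $\xi m(\xi)$ is increasing, $\kappa_n>0$.

\begin{lemma}\label{lem:transport}
Let $P<\infty$, and let $b$ be the mean of two $P$-profiles, rescaled as above. For $g\in L^1(0,\pi)$ and $g_n=\frac2\pi\int_0^\pi g(x)\sin((n+\frac12)x)\,\rd x$,
\[
\frac\pi2\sum_{n\ge0}\kappa_ng_n^2\le\int_0^\pi bg^2\,\rd x .
\]
\end{lemma}

\begin{proof}
By truncation and Fatou's lemma we may assume that $g\in L^2(0,\pi)$. Let $F(x)=x-\sin x$, and define an increasing homeomorphism $\tau$ of $[0,\pi]$ by $F(2\tau(x))=2F(x)$. Then
\[
\sin^2(\tau(x))\,\tau'(x)=\sin^2(x/2).
\]
Since $F(x)\le2F(x)\le F(2x)$ on $[0,\pi]$, we have $\frac x2\le\tau(x)\le x$. The quotient $F(x)/\sin^3(x/2)$ increases on $(0,2\pi)$. This is clear on $[\pi,2\pi)$, and on $(0,\pi]$ it equals $4\int_0^1t^2(1-t^2\sin^2(x/2))^{-1/2}\,\rd t$. Comparing its values at $x$ and $2\tau(x)$ gives $\sin^3\tau\le2\sin^3(x/2)$, so that
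\begin{equation}\label{eq:tau}
(\tau')^{-2}\le2^{4/3}<3 .
\end{equation}
Define a unitary operator $U$ on $L^2(0,\pi)$ by
\[
g(x)=\sin(x/2)\,r(x)\quad\longmapsto\quad Ug(y)=\sin(y)\,r(\tau^{-1}(y)).
\]
As $b$ is nondecreasing and $\tau(x)\le x$,
\begin{equation}\label{eq:moved}
\int_0^\pi b\,(Ug)^2\,\rd y=\int_0^\pi b(\tau(x))g(x)^2\,\rd x\le\int_0^\pi bg^2\,\rd x .
\end{equation}

Let $D$ be $-\partial_x^2$ on $(0,\pi)$ with Dirichlet conditions. Let $B$ be the self-adjoint operator with eigenfunctions $\sin((n+\frac12)x)$ and eigenvalues $3(n+\frac12)^2+\frac14=1+3\Lambda_n$, where $\Lambda_n=n(n+1)$. If $g$ is a finite combination of these, $r$ is a cosine polynomial, and $r\circ\tau^{-1}$ is Lipschitz by \eqref{eq:tau}. Thus $Ug\in H_0^1(0,\pi)$, and integrations by parts give
\begin{align*}
\int_0^\pi((Ug)')^2\,\rd y&=\int_0^\pi\Big(g^2+\sin^2(x/2)\frac{(r')^2}{(\tau')^2}\Big)\rd x\\
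&\le\int_0^\pi\big(g^2+3\sin^2(x/2)(r')^2\big)\,\rd x
=\int_0^\pi\big(3(g')^2+\tfrac14g^2\big)\,\rd x=(Bg,g).
\end{align*}
Such $g$ are a form core for $B$, so $U^*DU\le B$ in the sense of forms. It follows that $(s^2+B)^{-1}\le U^*(s^2+D)^{-1}U$ for all $s>0$. Furthermore,
\[
\kappa_n=\E\frac{s^2(s^2-\Lambda_n)}{(s^2+\Lambda_n)^2+s^2}\le\E\frac{s^2}{s^2+1+3\Lambda_n},
\]
because $(s^2-\Lambda)(s^2+1+3\Lambda)=(s^2+\Lambda)^2+s^2-\Lambda-4\Lambda^2$. On odd periodic functions $L=\E[s^2(s^2+D)^{-1}]$. Hence, for every $g\in L^2(0,\pi)$,
\[
\frac\pi2\sum_{n\ge0}\kappa_ng_n^2\le\E\big(s^2(s^2+B)^{-1}g,g\big)\le(LUg,Ug)\le\int_0^\pi b\,(Ug)^2\,\rd y,
\]
where the last step is \eqref{eq:odd} for the two profiles. Now use \eqref{eq:moved}.
\end{proof}

\begin{proposition}\label{prop:crest}
Let $b=\frac12(h_1+h_2)$ for two $P$-profiles, and let $v\in X_P$ solve \eqref{eq:linear}. Assume that $b(0)>0$ or that $v=h_1-h_2$. If $v(0)=0$, then $v\equiv0$. For $P=\infty$ one has, whatever the value of $v(0)$,
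\begin{equation}\label{eq:identity}
\int_0^\infty b'v^2\,\rd x+(b(\infty)-1)v(\infty)^2+\E\big[(L_sv(0))^2\big]=b(0)v(0)^2 .
\end{equation}
\end{proposition}

\begin{proof}
We first check that $v$ is locally absolutely continuous with $\|v'\|_*<\infty$. For $v=h_1-h_2$ this follows from Proposition~\ref{prop:profile}. If $b(0)>0$, split $K=K^{(1)}+K^{(2)}$ with $\|K^{(1)}\|_{L^1}\le\frac12b(0)$ and $K^{(2)}\in C_c^\infty(\R)$. The differences $\Delta_tv=v(\cdot+t)-v$ satisfy $b\Delta_tv=L\Delta_tv-v(\cdot+t)\Delta_tb$, whence
\[
b(0)\|\Delta_tv\|_*\le\tfrac12b(0)\|\Delta_tv\|_*+O(|t|).
\]
So $v$ has uniformly bounded variation on unit intervals. Then $Lv$ has the asserted regularity, and by \eqref{eq:linear} so has $v$. In particular,
\begin{equation}\label{eq:product}
2v\,(Lv)'=2v\,(bv)'=b'v^2+(bv^2)'\qquad\text{a.e.}
\end{equation}

\smallskip
\noindent\textbf{Case 1.} Let $P=\infty$. Integrating \eqref{eq:product} and using Lemma~\ref{lem:hamilton} gives \eqref{eq:identity}. Since $b(\infty)>1$ and $b'>0$ a.e.\ in $(0,\infty)$, the condition $v(0)=0$ forces $v\equiv0$.

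\smallskip
\noindent\textbf{Case 2.} Let $P<\infty$ and $v(0)=0$, and rescale to period $2\pi$. If $b(0)>0$, then $bv=Lv-Lv(0)$, and two applications of Lemma~\ref{lem:second} give $|v|\lesssim|x|$. If $b(0)=0$, then $h_1(0)=h_2(0)=0$, and Lemma~\ref{lem:cusp} gives
\[
|v|+b\lesssim|x|^{1/2},\qquad|(Lv)'|=|h_1h_1'-h_2h_2'|\lesssim|x|^{1/2}|b'| .
\]
Put $g=v/\sin(x/2)\in L^1(0,\pi)$ and $u=v\cot(x/2)$. In either situation these bounds allow us to multiply \eqref{eq:product} by $2\cot(x/2)$ and integrate by parts, without boundary terms:
\begin{equation}\label{eq:cot}
4\int_0^\pi u\,(Lv)'\,\rd x=2\int_0^\pi\cot(x/2)\,b'v^2\,\rd x+\int_0^\pi bg^2\,\rd x<\infty .
\end{equation}
For $n\ge1$, the $n$th cosine coefficient of $v=g\sin(x/2)$ is $\frac12(g_n-g_{n-1})$. The $n$th sine coefficients of $(Lv)'$ and of $u=g\cos(x/2)$ are thus $\frac12\Omega_n(g_{n-1}-g_n)$ and $\frac12(g_{n-1}+g_n)$. The Fej\'er means of $u$ converge to $u$ on $(0,\pi)$. Like $u$, they are uniformly $O(1)$ if $b(0)>0$, and uniformly $O(|x|^{-1/2})$ if $b(0)=0$. By dominated convergence, the left-hand side of \eqref{eq:cot} is the Ces\`aro limit of
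\[
\frac\pi2\sum_{n=1}^N\Omega_n(g_{n-1}^2-g_n^2)=\frac\pi2\sum_{n=0}^{N-1}\kappa_ng_n^2-\frac\pi2\Omega_Ng_N^2 .
\]
By Lemma~\ref{lem:transport} it is at most $\int_0^\pi bg^2\,\rd x$. Hence $\int_0^\pi\cot(x/2)b'v^2\,\rd x\le0$, and $v\equiv0$.
\end{proof}

\section{The classification of solitary and periodic waves}\label{sec:classification}
\noindent We begin with the parameter $\eps$, which works for all periods at once. The only existence result needed is the following, from \cite[Section 6]{EW19}. For each finite $P$ there is a continuous curve of even $P$-periodic solutions of \eqref{eq:steady}, strictly decreasing on $I_P$, which issues from $(\varphi,\mu)=(0,m_P)$ and along which $\mu-2\varphi(0)$ comes arbitrarily close to $0$.

\begin{theorem}\label{thm:curve}
For every $P\in(0,\infty]$ and $\eps\in[0,m_P)$ there is exactly one $P$-profile $h_{P,\eps}$ with $h_{P,\eps}(0)=\eps$, and there are no others. Let $\nu_{P,\eps}$ be the corresponding number from Proposition~\ref{prop:profile}. The map $\eps\mapsto(h_{P,\eps},\nu_{P,\eps})\in X_P\times\R$ is continuous on $[0,m_P)$ and real-analytic on $(0,m_P)$. Moreover,
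\begin{equation}\label{eq:uniform}
\lim_{P\to\infty}\ \sup_{0\le\eps<m_P}\Big(\|h_{P,\eps}-h_{\infty,\eps}\|_{L^\infty(I_P)}+|\nu_{P,\eps}-\nu_{\infty,\eps}|\Big)=0 .
\end{equation}
\end{theorem}

\begin{proof}
Uniqueness is Proposition~\ref{prop:crest} with $v=h_1-h_2$, and the restriction on $\eps$ is in Proposition~\ref{prop:profile}.

For the remaining claims we use a compactness argument similar to that in \cite{ENW}. Let $h_j$ be $P_j$-profiles, where either $P_j=P$ for all $j$ or $P_j\to P=\infty$, and suppose that $h_j(0)\to\eps<m_P$. Since $0\le h_j\le2$,
\[
|h_j(x)-h_j(y)|^2\le|h_j(x)^2-h_j(y)^2|\le4\|K(\cdot+x-y)-K\|_{L^1}.
\]
Along a subsequence, $h_j\to h$ locally uniformly and $A_j\to A$. The limit is even, nondecreasing on $I_P$, and solves \eqref{eq:h}. It also satisfies \eqref{eq:odd}, as one sees by first taking $g\in C_c(I_P)$. The norm of $L$ on odd functions is $m_P$, so the constant $\eps$ violates \eqref{eq:odd}. Thus $h$ is a $P$-profile with $h(0)=\eps$, and by uniqueness the whole sequence converges. The convergence is uniform on $I_{P_j}$ also when $P=\infty$, because $h_j$ is monotone there and $h_j\le2-\nu_j\to h(\infty)$.

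For finite $P$, the curve from \cite{EW19} provides a profile for each $\eps\in(0,m_P)$. The compactness argument extends existence to $\eps=0$ and to $P=\infty$, and proves continuity. It also proves \eqref{eq:uniform} along sequences $P_j\to\infty$, $\eps_j\to\eps<1$. If instead $\eps_j\to1$, the bounds $\eps\le h\le2-\eps$ and $\eps<\nu<1$ suffice.

To prove analyticity, let $h=h_{P,\eps}$ with $\eps>0$. The polynomial map $(h,A)\mapsto(\frac12h^2-Lh-A,h(0))$ of $X_P\times\R$ into itself has the derivative
\[
(v,c)\mapsto(hv-Lv-c,v(0)),
\]
which is injective by Proposition~\ref{prop:crest}. It is Fredholm of index zero, since $h-L$ is. Indeed, for $P<\infty$ multiplication by $h$ is invertible and $L$ is compact. For $P=\infty$ and $\mu=h(\infty)>1$,
\[
h-L=\tfrac h\mu(\mu-L)+\big(\tfrac h\mu-1\big)L
\]
is again the sum of an invertible and a compact operator. The derivative is thus an isomorphism, and the analytic inverse function theorem shows that our continuous curve is analytic.
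\end{proof}

\noindent To replace $\eps$ by the height of a solitary wave, we need to compare height and speed.

\begin{proposition}\label{prop:speed}
For a bell-shaped solitary wave, let $a=\varphi(0)$ and $\eta=1+a-\mu$. Then
\[
2\eta(1-\eta)<a<3\eta(1-\eta).
\]
In particular, $1<\mu<\frac43$.
\end{proposition}

\begin{proof}
The function
\[
Y_s=1-\frac{L_s\varphi(0)}a=\int_0^\infty e^{-sx}\,\frac{-\varphi'(x)}a\,\rd x
\]
is the Laplace transform of a probability density. Equation \eqref{eq:steady} at $x=0$ gives $\E[1-Y]=\mu-a$. Lemma~\ref{lem:hamilton} with $v=\varphi$ and $(L\varphi)'=(\mu-2\varphi)\varphi'$ gives $\E[(1-Y)^2]=\mu-\frac43a$. That is,
\begin{equation}\label{eq:moments}
\E Y=\eta,\qquad\E[Y^2]=\eta-\tfrac a3,\qquad\Var Y=\eta(1-\eta)-\tfrac a3 .
\end{equation}
As $Y_s$ is strictly decreasing, $\Var Y>0$. This is the upper bound for $a$, and it yields $\mu<1+2\eta-3\eta^2\le\frac43$.

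For the lower bound, note that $Y_{5/2}\le\frac32\eta$ by Lemma~\ref{lem:numbers}(i). Since $\varphi>0$ and $L\varphi=(\mu-\varphi)\varphi$, Schur's test gives $\int_\R\chi L\chi\,\rd x\le\int_\R(\mu-\varphi)\chi^2\,\rd x$ for $\chi\in L^2(\R)$. For $\chi=\sqrt k\,e^{-k|x|}$ one computes
\[
\int_\R\chi^2\,\rd x=1,\qquad\int_\R\varphi\chi^2\,\rd x=a(1-Y_{2k}),\qquad\int_\R\chi L_s\chi\,\rd x=1-\frac{k^2}{(k+s)^2}.
\]
With $k=\frac54$ and Lemma~\ref{lem:numbers}(ii), we obtain
\[
\eta\le\tfrac1{10}+aY_{5/2}\le\tfrac1{10}+\tfrac32a\eta .
\]
Suppose now that $a\le2\eta(1-\eta)$. Then $\eta-3\eta^2+3\eta^3\le\frac1{10}$, or equivalently $(1-3\eta)^3\ge\frac1{10}$, so that $\eta<0.18$. For $s\ge\frac\pi2>\frac{25}{16}$, Jensen's inequality gives
\[
Y_s\le Y_{5/2}^{5/8}\le(\tfrac32\eta)^{5/8}<\tfrac13(1+2\eta).
\]
The last step holds because $\eta^{5/8}/(1+2\eta)$ increases on $(0,0.18]$ and $0.27^{5/8}<0.45$. Hence $\E[Y^2]<\frac13\eta(1+2\eta)$. By \eqref{eq:moments} this says that $a>2\eta(1-\eta)$, a contradiction.
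\end{proof}

\begin{theorem}\label{thm:height}
Along the curve of solitary waves,
\[
-1<\frac{\rd\varphi(0)}{\rd\eps}<0\qquad\text{and}\qquad\Big|\frac{\rd\mu}{\rd\eps}\Big|<1,\qquad0<\eps<1 .
\]
The maps $\eps\mapsto\varphi(0)$ and $\eps\mapsto\lambda$ are decreasing homeomorphisms of $[0,1)$ onto $(0,\frac{\mu_*}2]$ and $(0,1]$, respectively, and analytic diffeomorphisms between the open intervals.
\end{theorem}

\begin{proof}
Let a dot denote $\rd/\rd\eps$, and keep the notation of the previous proof. From $\eps=1-a-\eta$ and $\mu=1+a-\eta$ we have
\begin{equation}\label{eq:dots}
\dot a+\dot\eta=-1,\qquad\dot\mu=\dot a-\dot\eta .
\end{equation}
The function $v=\dot h$ solves \eqref{eq:linear} with $b=h$, $v(0)=1$ and $v(\infty)=\dot\mu$. Since $L_sh(0)=\eps+2aY_s$, identity \eqref{eq:identity} gives
\begin{equation}\label{eq:strict}
(a-\eta)(\dot a-\dot\eta)^2+\E\big[(1+2\dot aY+2a\dot Y)^2\big]<1-a-\eta .
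\end{equation}
The $L_s$ are contractions on $X_\infty$, so \eqref{eq:moments} may be differentiated under $\E$. Thus $\E\dot Y=\dot\eta$ and $2\E[Y\dot Y]=\dot\eta-\frac13\dot a$, and the mean in \eqref{eq:strict} equals
\[
1+4(\dot a\eta+a\dot\eta)+4\dot a^2\eta-\tfrac83a\dot a^2+4a\dot a\dot\eta+4a^2\E[\dot Y^2].
\]
Cancel the term $1$ in \eqref{eq:strict}, and use $\dot a+\dot\eta=-1$ to make the remaining terms quadratic in the derivatives. The terms containing the factor $\eta$ cancel, leaving $4a^2\E[\dot Y^2]<2a\dot\eta^2+\frac23a\dot a^2$. Equivalently,
\[
\tfrac23a\Var\dot Y<\tfrac13(1-2a)\dot\eta^2+\tfrac19\dot a^2 .
\]
Twice the covariance of $Y$ and $\dot Y$ is $(1-2\eta)\dot\eta-\frac13\dot a$, and $\Var Y<\frac a6$ by Proposition~\ref{prop:speed}. The Cauchy--Schwarz inequality therefore yields
\[
\big((1-2\eta)\dot\eta-\tfrac13\dot a\big)^2\le4\Var Y\Var\dot Y<\tfrac13(1-2a)\dot\eta^2+\tfrac19\dot a^2,
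\]
which simplifies to
\[
\big(3(1-2\eta)^2-(1-2a)\big)\dot\eta^2<2(1-2\eta)\dot a\dot\eta .
\]
The left-hand side is nonnegative, as $(1-2\eta)^2>1-2a$ by Proposition~\ref{prop:speed}. Since $1-2\eta=\eps+\mu-1>0$, we find $\dot a\dot\eta>0$. By \eqref{eq:dots}, $\dot a,\dot\eta\in(-1,0)$ and $|\dot\mu|<1$.

Finally, $\lambda=1-\eps/\nu$ with $\nu=2-\mu\in(\eps,1)$, so $\dot\lambda=-(\nu+\eps\dot\mu)/\nu^2<0$. At $\eps=0$ we have $a=\frac{\mu_*}2$ and $\lambda=1$, and both quantities tend to zero as $\eps\to1$.
\end{proof}

\noindent We may now write $(\varphi_\lambda,\mu_\lambda)$ for \emph{the} bell-shaped solitary wave satisfying \eqref{eq:lambda}. It must be the wave of \cite{ENW}, and the convergence proved there improves as follows.

\begin{corollary}\label{cor:limit}
For $P<\infty$ and $\lambda\in(0,1]$, let $(\varphi_{P,\lambda},\mu_{P,\lambda})$ be any bell-shaped wave of period $P$ with $\varphi_{P,\lambda}(0)=\frac\lambda2\mu_{P,\lambda}$. Then, as $P\to\infty$,
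\[
\sup_{|x|\le P/2}\big|\varphi_{P,\lambda}(x)+1-\mu_{P,\lambda}-\varphi_\lambda(x)\big|+|2-\mu_{P,\lambda}-\mu_\lambda|\to0,
\]
uniformly in $\lambda$. For each $\lambda$, the periodic wave is unique when $P$ is large enough.
\end{corollary}

\begin{proof}
Extend the solitary curve continuously to $\eps=1$ by $h\equiv1$, $\nu=1$ and $\lambda=0$. Let $P_j\to\infty$ and $\lambda_j\to\lambda\in[0,1]$. The crest values of the profiles satisfy $\eps_j=(1-\lambda_j)\nu_{P_j,\eps_j}$. By \eqref{eq:uniform}, each limit point $\eps$ satisfies $\eps=(1-\lambda)\nu_{\infty,\eps}$, and by Theorem~\ref{thm:height} this determines $\eps$. The convergence now follows from \eqref{eq:uniform} and the continuity of the solitary curve.

For $\lambda=1$ uniqueness holds for all $P$, since $\eps=0$. Let $\lambda<1$, and suppose that $h_j\ne\tilde h_j$ are $P_j$-profiles of relative height $\lambda$, with $P_j\to\infty$. Their mean $b_j$ approaches $h=\mu-2\varphi_\lambda$ uniformly on $I_{P_j}$, where $\mu=\mu_\lambda$ and $h(0)>0$. The functions $v_j=(h_j-\tilde h_j)/\|h_j-\tilde h_j\|_\infty$ solve $b_jv_j-Lv_j=c_j$ with bounded constants $c_j$, and are therefore equicontinuous. Along a subsequence, $v_j\to v$ locally uniformly, $c_j\to c$, and $hv-Lv=c$. Since
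\[
(\mu-L)\Big(v-\frac c{\mu-1}\Big)=(\mu-h)v
\]
vanishes at infinity, a Neumann series shows that $v\in X_\infty$ and $v(\infty)=c/(\mu-1)$. The relations $A=\frac12\nu^2-\nu$ and $\eps=(1-\lambda)\nu$ for $h_j$ and $\tilde h_j$ give in the limit $v(0)=-(1-\lambda)v(\infty)$. On the other hand, $v=v(0)\dot h$ by Proposition~\ref{prop:crest}, so $v(\infty)=v(0)\dot\mu$. As $|\dot\mu|<1$, we conclude that $v\equiv0$ and $c=0$.

Points $x_j\in[0,P_j/2]$ with $|v_j(x_j)|=1$ must then tend to infinity, so $b_j(x_j)\to\mu>1$. But the equation for $v_j$ gives $b_j(x_j)\le1+|c_j|\to1$, a contradiction.
\end{proof}

\noindent It remains to show that the speed cannot serve as a parameter. We use the result of \cite[Section 3]{EMV} that a highest wave, periodic or solitary, satisfies $\varphi(0)-\varphi(x)=(\sqrt{\pi/8}+o(1))|x|^{1/2}$ as $x\to0$.

\begin{proposition}\label{prop:samespeed}
For every $P\in(0,\infty]$ there is a sequence of positive $\eps_j\to0$ with $\nu_{P,\eps_j}=\nu_{P,0}$.
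\end{proposition}

\begin{proof}
Let $b_\eps=\frac12(h_{P,\eps}+h_{P,0})$, and consider the self-adjoint operators $S_\eps=b_\eps-L$ on the even functions in $L^2(\R/P\Z)$, or in $L^2(\R)$ if $P=\infty$. They depend continuously on $\eps\in[0,m_P)$ in norm. For $\eps>0$, $S_\eps$ is the sum of a uniformly positive and a compact operator. This is clear for $P<\infty$. For $P=\infty$ the positive part is $\theta(b_\eps(\infty)-L)\theta$, with $\theta=(b_\eps/b_\eps(\infty))^{1/2}$. Hence the number $n(\eps)$ of negative eigenvalues is finite, and it is constant near any $\eps>0$ at which $S_\eps$ is injective.

Let $\chi_t=t^{-3/4}\mathbf 1_{[-t,t]}$. Since $b_0(x)\sim\sqrt{\pi|x|/2}$ and $K_P(x)\sim(2\pi|x|)^{-1/2}$ at the origin,
\[
\lim_{t\to0}(S_0\chi_t,\chi_t)=\frac43\sqrt{\frac\pi2}-\frac{16}{3\sqrt\pi}<0 .
\]
For fixed $t$ we have $|(S_0\chi_t,\chi_r)|\le\|S_0\chi_t\|_\infty\|\chi_r\|_{L^1}\to0$ as $r\to0$. Choosing $1\gg t_1\gg\dots\gg t_N$, we see that $S_0$ is negative definite on subspaces of any finite dimension $N$. Thus $n(\eps)\to\infty$ as $\eps\to0$, and there are arbitrarily small $\eps>0$ for which $S_\eps z=0$ has a solution $z\ne0$.

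Fix such $\eps$ and $z$. As $z=Lz/b_\eps$ and $K\in L^{4/3}(\R)$, Young's inequality gives first $z\in L^4$, and then $z\in X_P$. The function
\[
v=z(0)(h_{P,\eps}-h_{P,0})-\eps z
\]
vanishes at the origin and solves $b_\eps v-Lv=z(0)(A_\eps-A_0)$, where $A_\eps$ and $A_0$ are the constants in \eqref{eq:h}. By Proposition~\ref{prop:crest}, $v\equiv0$. This forces $z(0)\ne0$, and then $A_\eps=A_0$. Hence $\nu_{P,\eps}=\nu_{P,0}$.
\end{proof}

\end{document}
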